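\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sN}{\mathscr{N}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sQ}{\mathscr{Q}}
\newcommand{\sT}{\mathscr{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hc}{\widehat{\mathrm c}}
\newcommand{\hch}{\widehat{\mathrm{ch}}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Rm}{Rm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
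\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{thm}
\theoremstyle{remark}
\newtheorem{setup}[thm]{Setup}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{subclaim}[equation]{Claim}

\title[A gap theorem for quotients of Abelian varieties]{A gap theorem for finite quotients of Abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Among klt projective varieties with numerically trivial canonical class, the quotients of Abelian varieties by finite groups acting freely in codimension one are those whose second orbifold Chern class vanishes. We prove a gap version of this criterion, with a constant $\delta_n>0$ depending only on the dimension. If $\hc_2(X)\cdot L^{n-2}<\delta_n(L^n)^{1-2/n}$ for some ample divisor $L$, then $X$ contracts birationally onto such a quotient or carries a pseudo-effective divisor of intermediate numerical dimension. In particular, in dimension at least three, the degree of a simply connected Calabi--Yau manifold of Picard number one is bounded in terms of its second Chern number, and this number determines the manifold up to finitely many deformation types. Along the way we show that a semistable sheaf of degree zero with small second Chern character becomes pseudo-effective after a twist of small degree.
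\end{abstract}

\maketitle

\section{Introduction}

This paper gives a quantitative form of the numerical characterization of finite quotients of Abelian varieties. By a \emph{Calabi--Yau variety} we mean a complex projective klt variety $X$ with $K_X\equiv 0$. By a \emph{torus quotient} we mean the quotient of an Abelian variety by a finite group acting freely in codimension one. The characterization is due to Yau \cite{Yau78} for manifolds, to Shepherd-Barron and Wilson \cite{SBW94} for canonical threefolds, to Greb, Kebekus and Peternell \cite{GKP16} for varieties smooth in codimension two, and to Lu and Taji \cite{LT18} in general:

\begin{quote}
\refstepcounter{equation}\label{LT}(\theequation)\ \emph{Let $X$ be a Calabi--Yau variety of dimension $n\geq2$ and $L$ an ample divisor. Then $\hc_2(X)\cdot L^{n-2}\geq 0$, with equality if and only if $X$ is a torus quotient.}
\end{quote}

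Here $\hc_2(X)$ is the second $\bQ$-Chern class, or orbifold Chern class, of the tangent sheaf; see \cite[Sect.~2]{LT18}. On a manifold, $\hc_2(X)\cdot L^{n-2}$ is a dimensional constant times the integral of $|\Rm|^2$ for the Ricci-flat metric in the class of $L$. So it measures how far $X$ is from being flat, and one wants to know whether it can be small without being zero. The scale-invariant quantity to consider is
\[
\hc_2(X)\cdot L^{n-2}\big/(L^n)^{1-2/n}.
\]
For $n\geq 3$, integrality gives no lower bound for it, since the degrees of Calabi--Yau manifolds are not known to be bounded, even in Picard number one. The usual compactness theorems for Einstein metrics do not apply either, since the metrics may collapse.

Our first result concerns sheaves. By the theorems of Donaldson, Uhlenbeck--Yau and Simpson, extended to klt spaces in \cite{LT18}, a semistable reflexive sheaf with vanishing first and second $\bQ$-Chern characters is flat on the smooth locus. The following statement survives when the second character is only small. Its constant depends neither on the variety nor on the rank.

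\begin{thm}\label{sheaves}
Let $X$ be a normal projective variety of dimension $n\geq 2$ with only quotient singularities in codimension two, $L$ an ample $\bQ$-divisor and $\tau>0$. Let $\sE\neq0$ be an $L$-semistable reflexive sheaf with
\[
\hch_1(\sE)\cdot L^{n-1}=0,\qquad \hch_2(\sE)\cdot L^{n-2}>-\tau^2L^n .
\]
Then there are an effective $\bQ$-divisor $D$ and an integer $k>0$ such that
\[
D\cdot L^{n-1}\leq 3n\tau L^n\qquad\text{and}\qquad H^0\bigl(X,(\Sym^{k}\sE\otimes\sO_X(kD))^{**}\bigr)\neq0 .
\]
If $g:X_1\to X$ is a finite cover, the same conclusion holds on $(X_1,g^*L)$ for every nonzero torsion-free quotient of $(g^*\sE)^{**}$.
\end{thm}

We call a $\bQ$-factorial Calabi--Yau variety \emph{unfibred} if every pseudo-effective Weil divisor on it is big or has numerical dimension zero. Varieties of Picard number one are unfibred. Our main theorem is the following.

\begin{thm}\label{main}
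For every $n\geq2$ there is a constant $\delta_n>0$ with the following property. Let $X$ be an unfibred $\bQ$-factorial Calabi--Yau variety of dimension $n$. Then either there is a birational contraction from $X$ onto a torus quotient, or
\begin{equation}\label{gap}
\hc_2(X)\cdot L^{n-2}\ \geq\ \delta_n\,(L^n)^{1-2/n}
\end{equation}
for every ample $\bR$-divisor $L$ on $X$.
\end{thm}

On a manifold, (\ref{gap}) says that $\int|\Rm|^2\geq\delta'_n\operatorname{Vol}^{1-2/n}$ for the Ricci-flat metric in the class of $L$. No bound on the diameter or on the volume of balls is assumed. Read in the other direction, (\ref{gap}) is a bound for the degree.

\begin{cor}\label{rankone}
Let $X$ be a $\bQ$-factorial Calabi--Yau variety of dimension $n\geq3$ and Picard number one which is not a torus quotient. Then every ample Weil divisor $H$ satisfies
\[
H^n\leq\bigl(\delta_n^{-1}\,\hc_2(X)\cdot H^{n-2}\bigr)^{n/(n-2)} .
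\]
Those $X$ on which some such $H$ has $\hc_2(X)\cdot H^{n-2}\leq c$ form a bounded family, for each $c$. In particular, simply connected Calabi--Yau $n$-folds of Picard number one with a given value of $\mathrm c_2\cdot H^{n-2}$ fall into finitely many deformation types.
\end{cor}

We deduce Theorem~\ref{main} from a statement valid for all $\bQ$-factorial Calabi--Yau varieties.

\begin{thm}\label{trichotomy}
For every $n\geq2$ and $\eta>0$ there is $\delta>0$ with the following property. Let $X$ be a $\bQ$-factorial Calabi--Yau variety of dimension $n$ and $L$ an ample $\bQ$-divisor with $\hc_2(X)\cdot L^{n-2}<\delta\,(L^n)^{1-2/n}$. Then one of the following holds.
\begin{enumerate}
\item There is a birational contraction from $X$ onto a torus quotient.
\item There is a birational contraction from $X$ onto a Calabi--Yau variety whose tangent sheaf is decomposable.
\item There is a pseudo-effective Weil divisor $B$ on $X$, of numerical dimension strictly between $0$ and $n$, with $B\cdot L^{n-1}<\eta\,(L^n)^{1-1/n}$.
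\end{enumerate}
\end{thm}

\begin{rem}
The three cases describe the familiar ways of making the ratio tend to zero. For (1), shrink the exceptional divisors of the crepant resolution of $E^3/\mu_3$, where $E$ is the Fermat cubic. For (2), shrink the second factor of the product of a K3 surface and an elliptic curve. For (3), shrink the Abelian surface fibres of a Schoen threefold. Our argument does not show that the small factors or fibres in (2) and (3) must be torus quotients, and it gives no explicit value for $\delta$.
\end{rem}

\begin{rem}[Almost vanishing of both Chern classes]
In Theorem~\ref{trichotomy} it is enough to assume that $X$ is $\bQ$-factorial and klt, that $K_X$ is nef and that $K_X\cdot L^{n-1}<\delta(L^n)^{1-1/n}$, together with the bound on $\hc_2$. Indeed, for small $\delta$ the divisor $K_X$ cannot be big by \cite[Thm.~1.3]{HMX14}. So either $K_X\equiv0$ or (3) holds with $B=K_X$.
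\end{rem}

Later work on (\ref{LT}) has extended the equality case, for instance to K\"ahler spaces and to pairs \cite{CGG24}. The inequalities for polarized Calabi--Yau threefolds in \cite{KW14} bound Chern numbers in terms of the degree, which is the direction opposite to (\ref{gap}); see also \cite{Kan26}. For hyperk\"ahler manifolds, (\ref{gap}) follows from the formula of Hitchin and Sawon \cite{HS01}, which expresses the ratio by a characteristic number. The Riemannian models for our result are Gromov's almost flat theorem \cite{Gro78} and the estimates of Cheeger and Tian \cite{CT06} in real dimension four.

The proof runs as follows. For Theorem~\ref{sheaves} we test against a movable curve class, and adapt the K\"ahler form to this class before choosing a metric on the bundle. Adapting the form to the test class is a device we know from \cite{Pop16}; the equation needed here was solved by Fang and Ma \cite{FM24}. Next we apply Theorem~\ref{sheaves} to the cotangent sheaf. This produces large linear systems on the projectivized tangent bundles of $X$ and of $X\times X$. Outside the three listed cases, we determine their Seshadri constants up to bounded factors. This step uses the successive minima of Ambro and Ito \cite{AI20}, Birkar's lower bound for volumes \cite{Bir23}, the singular decomposition theorem \cite{Dru18,GGK19,HP19}, and (\ref{LT}) itself. Finally, a determinant of jets along the diagonal shows that the two estimates are incompatible. The idea of using such a determinant comes from OpenAI's work on nonvanishing and on the index conjecture \cite{OAI26a,OAI26b}; a version with ordinary jets appears in \cite{LA26}. No result of these three preprints is used.

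\section{Preliminaries on Calabi--Yau varieties and weak positivity}

In this section we fix conventions and recall the structure theory of Calabi--Yau varieties. We then prove some elementary estimates.

\subsection{Reflexive operations and degrees}
We identify a torsion-free sheaf on a normal variety with its restriction to a smooth open set, with complement of codimension at least two, on which it is locally free. Thus tensor operations, pull-backs and spaces of sections are understood in the reflexive sense. We write $\sT_X$ and $\Omega_X$ for the tangent and cotangent sheaves. A \emph{tensor sheaf} is a direct summand of some $\sT_X^{\otimes a}\otimes\Omega_X^{\otimes b}$. The bundle $\bP(\sE)$ of rank one quotients is formed over the open set above. Its projection is $\pi$ and its tautological class is $\xi$.

A \emph{finite cover} $g:X_1\to X$ is a finite surjective morphism from a normal variety. Given an ample $\bQ$-divisor $L$ on $X$ and a sheaf or divisor $\sG$ on $X_1$, we put
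\[
\deg\sG=\mathrm c_1(\sG)\cdot(g^*L)^{n-1}/\deg g .
\]
A \emph{general curve} is a very general complete intersection of large multiples of the polarization. Semistability is preserved by finite pull-back, by tensor operations and by restriction to a general curve \cite{Fle84,HL10}.

Weil divisors have integer coefficients. A \emph{birational contraction} is a birational map to a $\bQ$-factorial projective variety whose inverse contracts no divisor. A Calabi--Yau variety satisfies $K_X\sim_\bQ0$ by \cite{Nak04}, so the target of a birational contraction is again Calabi--Yau.

\subsection{Tensor sheaves and holonomy}

\begin{lem}\label{CP}
Tensor sheaves on a Calabi--Yau variety $X$ are semistable of degree zero for every polarization. If $X$ is $\bQ$-factorial and $\sO_X(-B)$ is a subsheaf of a tensor sheaf, then $B$ is pseudo-effective.
\end{lem}

\begin{proof}
The index one cover $Z$ of $X$ is canonical with $K_Z\sim0$, so each tensor sheaf on $Z$ is a summand of some $\Omega_Z^{\otimes m}$. On a resolution of $Z$, torsion-free quotients of $\Omega^{\otimes m}$ have pseudo-effective determinant by \cite[Thm.~1.3]{CP19}. Pushing forward to $X$ gives both statements.
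\end{proof}

\begin{thm}[{\cite{Dru18,GGK19,HP19}}]\label{hol}
Let $(X,L)$ be a polarized Calabi--Yau variety. Let $G$ be the holonomy group, at $x\in X_{\reg}$, of the singular Ricci-flat metric in the class of $L$, and let $G^\circ$ be its identity component.
\begin{enumerate}
\item Every saturated subsheaf of degree zero of a tensor sheaf is a parallel subbundle over $X_{\reg}$.
\item We have $T_xX=V_0\oplus V_1\oplus\dots\oplus V_s$ and $G^\circ=G_1\times\dots\times G_s$. For $j\geq1$ we have $\dim V_j\geq2$, and $G_j$ acts on $V_j$ as $\mathrm{SU}(V_j)$ or $\mathrm{Sp}(V_j)$ and trivially on the other summands. The group $G$ preserves $V_0$ and permutes $V_1,\dots,V_s$.
\item There is a quasi-\'etale cover $A\times Y_1\times\dots\times Y_s\to X$, with $A$ Abelian, which induces this decomposition and has holonomy group $G^\circ$.
\end{enumerate}
\end{thm}

In particular, $X$ is a torus quotient exactly when $V_0=T_xX$, and $\sT_X$ is indecomposable exactly when $G$ acts irreducibly.

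\subsection{Sections and divisors of small degree}

\begin{lem}\label{h0}
Let $(X,L)$ be a polarized Calabi--Yau variety of dimension $n\geq2$ and $P$ a $\bQ$-divisor with $\deg P\geq0$. As $k\to\infty$ with $kP$ integral, we have, uniformly for all tensor sheaves $\sH$,
\[
h^0\bigl(X,\sH(kP)\bigr)\leq\rank\sH\cdot\Bigl(\frac{(\deg P)^n}{n!\,(L^n)^{n-1}}+o(1)\Bigr)k^n .
\]
\end{lem}

\begin{proof}
Let $C$ be a general curve, cut out by members of $|lL|$, on which $\Omega_X$ is semistable. Then every $\sH|_C$ is semistable of degree zero. Filter the sections by their order of vanishing along $C$, whose conormal bundle is $\sO_C(-lL)^{\oplus(n-1)}$. This gives
\[
h^0\bigl(X,\sH(kP)\bigr)\leq\rank\sH\cdot\sum_{j\geq0}\binom{j+n-2}{n-2}\max\{0,\ kl^{n-1}\deg P-jl^nL^n+1\},
\]
and the sum has the stated asymptotics.
\end{proof}

\begin{lem}\label{small}
Let $(X,L)$ be a polarized $\bQ$-factorial Calabi--Yau variety of dimension $n\geq2$ and $B$ a pseudo-effective Weil divisor.
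\begin{enumerate}
\item If $B$ is big, then $\deg B\geq v_n(L^n)^{1-1/n}$, where $v_n>0$ depends only on $n$.
\item If $B$ has numerical dimension zero, there is a birational contraction $X\dashrightarrow X_B$ under which $B$ becomes numerically trivial.
\end{enumerate}
\end{lem}

\begin{proof}
By \cite[Cor.~1.4]{Bir23}, the volume of a big Weil divisor on $X$ is at least a positive constant depending only on $n$. So (1) follows from Lemma~\ref{h0} with $\sH=\sO_X$. In (2), $B$ is numerically equivalent to the negative part $N$ of its divisorial Zariski decomposition \cite[Chapt.~V]{Nak04}. For small $\epsilon>0$ the pair $(X,\epsilon N)$ is klt of numerical log Kodaira dimension zero. It has a minimal model by \cite{Gon11}, and on this model $N$ is contracted.
\end{proof}

We also need the following form of B\'ezout's inequality.

\begin{lem}\label{bezout}
Let $Y$ be a projective manifold of dimension $m$, $M$ a nef $\bQ$-divisor, and $I\neq0$ an ideal sheaf such that $M-E$ is nef on the blow-up of $I$, where $E$ is the exceptional divisor. Let $F$ be a sum of distinct irreducible components of $V(I)$ of codimension $p$, along which $I$ vanishes to order at least $\ell$. Then
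\[
\ell^p\,\alpha^{m-p}\cdot F\leq M^p\cdot\alpha^{m-p}\qquad\text{for every nef class }\alpha .
\]
\end{lem}

\begin{proof}
We may assume that $\alpha$ is very ample. Cutting by general members of $|\alpha|$, we may then assume that $p=m$, so that $F$ is a set of isolated points of $V(I)$. Now $M^m\geq M^m-(M-E)^m\geq E\cdot(M-E)^{m-1}$. Each point of $F$ contributes to the last number the Samuel multiplicity of $I$, which is at least $\ell^m$.
\end{proof}

\subsection{The defect of weak positivity}
Fix a normal projective variety $X$ with an ample $\bQ$-divisor $L$.

\begin{defn}
Let $\sQ$ be a torsion-free sheaf on a finite cover $X_1$ of $X$. We define $\rho(\sQ)$ as the infimum of $\deg D$ over all finite covers $f:X_2\to X_1$ and all effective Weil divisors $D$ on $X_2$ such that $f^*\sQ(D)$ is weakly positive in the sense of Viehweg.
\end{defn}

The standard properties of weak positivity \cite[Sect.~2.3]{Vie95} give the following. The number $\rho$ is finite and invariant under finite pull-back. It does not increase along generically surjective maps, and it is subadditive for $\oplus$ and $\otimes$. Moreover $\rho(\Sym^j\sQ)=j\rho(\sQ)$ and $\deg\sQ\geq-\rank\sQ\cdot\rho(\sQ)$.

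\begin{lem}\label{rho}
Let $\sQ$ be a torsion-free sheaf of rank $r$ on $X_1$.
\begin{enumerate}
\item We have $\rho(\sQ^*)\leq(2r-1)\rho(\sQ)+\deg\sQ$.
\item If the image of a map $\sH\to\Sym^j\sQ$ has no base point on the general fibre of $\bP(\sQ)$, then $j\rho(\sQ)\leq\rho(\sH)$.
\item If $\rho(\sQ)<\epsilon$, there is an effective $\bQ$-divisor $D$ on $X_1$ with $\deg D<\epsilon$ such that a multiple of $\xi+\pi^*D$ has no base point on the general fibre of $\bP(\sQ)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) If a divisor $N+D$ is weakly positive and $D\geq0$, then $N+D+\epsilon L\sim_\bQ D'\geq0$ for rational $\epsilon>0$, and $D'-N$ is $\bQ$-effective. Hence $\rho(-N)\leq\deg N+\rho(N)$. Now use $\rho(\det\sQ)\leq r\rho(\sQ)$ and $\sQ^*=\wedge^{r-1}\sQ\otimes(\det\sQ)^{-1}$.

(2) By the Nullstellensatz there is $b$ such that $\sH^{\otimes a}\otimes\Sym^b\sQ\to\Sym^{aj+b}\sQ$ is generically surjective for all $a$. So $(aj+b)\rho(\sQ)\leq a\rho(\sH)+b\rho(\sQ)$.

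(3) On a finite cover $f$ there are $k$ and an effective $\bQ$-divisor $D'$ with $\deg D'<\epsilon$ such that $\Sym^kf^*\sQ\,(kD')$ is generically generated. Given a point of the general fibre of $\bP(\sQ)$, a general section vanishes at none of its preimages. The norm of this section does not vanish at the point. So we can take $D=f_*D'/\deg f$.
\end{proof}

\section{Semistable reflexive sheaves with small $\bQ$-Chern classes}

The aim of this section is Theorem~\ref{sheaves}. We use three known results on a projective manifold $V$ of dimension $n\geq2$ with an ample $\bQ$-divisor $H$.

\begin{enumerate}
\item[(A)] (Toma \cite{Tom10}.) Let a class in $N_1(V)_\bR$ be positive on all nonzero pseudo-effective divisor classes. Then some smooth, closed, strictly positive $(n-1,n-1)$-form has the same intersection numbers with divisors.
\item[(B)] (Fang--Ma \cite[Thm.~1.10]{FM24}, for a form $\Lambda$ with components in bidegrees $(n-1,n-1)$ and $(n,n)$ only.) Let $\gamma$ be a smooth, closed, strictly positive $(n-1,n-1)$-form. Let $\nu$ be a positive volume form with $H^n=\gamma\cdot H+\int\nu$. If $\gamma\cdot S<nH^{n-1}\cdot S$ for every prime divisor $S$, then there is a K\"ahler form $\omega\in \mathrm c_1(H)$ with $\omega^n=\gamma\wedge\omega+\nu$.
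\item[(C)] (The Atiyah--Bott formula \cite{Jac16,Sib15}.) Let $E$ be a vector bundle whose Harder--Narasimhan slopes, repeated according to rank, are $\mu_1,\dots,\mu_r$. For a hermitian metric $h$ let $\Theta_h$ be $\frac{i}{2\pi}$ times its curvature. Then for every K\"ahler form $\omega\in\mathrm c_1(H)$,
\[
\inf_h\int_V|\Lambda_\omega\Theta_h|^2\,\omega^n=\frac{n^2}{H^n}\sum\mu_a^2 .
\]
\end{enumerate}

\begin{prop}\label{smooth}
In the notation of \textup{(C)}, assume that $\tau>0$ and
\begin{equation}\label{energy}
\frac{n}{2(n-1)H^n}\sum\mu_a^2-\ch_2(E)\cdot H^{n-2}<\tau^2H^n .
\end{equation}
Put $c=\sqrt{8n(n-1)}\,\tau H^n$, and let $Q\neq0$ be a locally free quotient of $E$. Then there is a pseudo-effective class $D$ on $V$ with $D\cdot H^{n-1}\leq c$ such that $\xi+\pi^*D$ is pseudo-effective on $\bP(Q)$.
\end{prop}

\begin{proof}
Suppose not. The pseudo-effective classes $D$ with $D\cdot H^{n-1}\leq c$ form a compact convex set. So there is a class $\Gamma\in N_1(\bP(Q))_\bR$, positive on all nonzero pseudo-effective classes, with $(\xi+\pi^*D)\cdot\Gamma<0$ for all these $D$. Scale $\Gamma$ so that the maximum of $\pi^*D\cdot\Gamma$ over pseudo-effective $D$ with $D\cdot H^{n-1}=1$ equals $1$. Then
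\begin{equation}\label{neg}
\xi\cdot\Gamma<-c .
\end{equation}

By (A) we may take $\Gamma$ to be a smooth, closed, strictly positive form. Since $\pi$ is a submersion, $\gamma=\pi_*\Gamma$ has the same properties. By our scaling, $\gamma\cdot S\leq H^{n-1}\cdot S$ for every effective divisor $S$, and $\gamma\cdot H\leq H^n$. So (B) applies to $\gamma/2$. It gives a K\"ahler form $\omega\in\mathrm c_1(H)$ with
\[
\gamma\wedge\omega\leq2\,\omega^n\qquad\text{at every point of }V .
\]

We now choose the metric on $E$. The Chern--Weil identity reads
\[
\int_V|\Theta_h|^2\omega^n=\int_V|\Lambda_\omega\Theta_h|^2\omega^n-2n(n-1)\ch_2(E)\cdot H^{n-2}.
\]
By (C) and (\ref{energy}) there is $h$ with $\int|\Theta_h|^2\omega^n<2n(n-1)\tau^2H^n$. The line bundle $\sO_{\bP(Q)}(1)$ is a quotient of $\pi^*E$, and curvature increases in quotients. So the Chern form of its quotient metric is at least $-\pi^*(|\Theta_h|\,\omega)$. Therefore
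\[
\xi\cdot\Gamma\geq-\int_V|\Theta_h|\,\omega\wedge\gamma\geq-2\int_V|\Theta_h|\,\omega^n\geq-2\Bigl(H^n\int_V|\Theta_h|^2\omega^n\Bigr)^{1/2}>-c .
\]
This contradicts (\ref{neg}).
\end{proof}

\subsection{Proof of Theorem~\ref{sheaves}}
Let $\sQ$ be a nonzero torsion-free quotient of $g^*\sE$. There is a finite cover $\widehat X\to X$ on which the reflexive pull-back of $\sE$ is locally free away from the preimage of a set of codimension three, and on which the $\bQ$-Chern classes are computed \cite[Sect.~2]{LT18}. Take a projective manifold $V$, generically finite over $X$, dominating $\widehat X$ and $X_1$. After blowing up, the pull-back of this sheaf modulo torsion is a vector bundle $E$, and the quotient $Q$ of $E$ determined by $\sQ$ is locally free.

Keep the letter $L$ for the pull-back to $V$. Then $E$ is $L$-semistable of degree zero. A general complete intersection surface in $X$ misses the set of codimension three, so $\ch_2(E)\cdot L^{n-2}>-\tau^2L^n$ on $V$.

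Let $A$ be ample on $V$ and put $H=L+sA$ with $s>0$ rational. The numbers $\mathrm c_1(\sG)\cdot L^j\cdot A^{n-1-j}$ are bounded above as $\sG$ runs through the subsheaves of $E$. Hence the Harder--Narasimhan slopes of $E$ with respect to $H$ are $O(s)$, and (\ref{energy}) holds for small $s$. Let $D_0$ be the class given by Proposition~\ref{smooth}. As $\xi$ is $\pi$-ample, $\xi+\pi^*(D_0+\epsilon A)$ is big for every $\epsilon>0$. Since $\sqrt{8n(n-1)}<3n$, we obtain an effective $\bQ$-divisor $D'$ on $V$ with $D'\cdot L^{n-1}\leq3n\tau L^n$ and a nonzero section of some $\Sym^kQ\,(kD')$.

Let $f:V\to X_1$ be the natural map. The norm of this section is a nonzero section of $\Sym^{k\deg f}\sQ\,(kf_*D')$. So $D=f_*D'/\deg f$ has the required properties. \qed

\section{Foliations attached to linear systems}

A linear system whose Seshadri constant is small compared with its volume defines a fibration. We first bound the conormal sheaf of this fibration. We then study such foliations on the projectivized tangent bundle of a Calabi--Yau variety.

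\subsection{Successive minima}
Let $Y$ be a projective manifold of dimension $m$, $M$ a big and semiample $\bQ$-divisor, and $y\in Y$ a very general point. Let $B_t(y)$ be the common zero set of all $s\in H^0(Y,kM)$, for all $k$, with $\ord_ys>kt$. Following \cite{AI20}, put
\[
\eps_j(M)=\min\{t\geq0:\operatorname{codim}_yB_t(y)<j\},\qquad 1\leq j\leq m .
\]
These numbers do not depend on $y$ and do not increase with $j$. The first is the \emph{width} $w(M)=\sup\{\ord_y(s)/k:s\neq0\}$. The last is the Seshadri constant $\eps(M)>0$. Ambro and Ito prove that
\begin{equation}\label{mink}
\eps_1(M)\cdots\eps_m(M)\leq M^m\leq m!\,\eps_1(M)\cdots\eps_m(M).
\end{equation}
We also use the differentiation lemma of \cite{EKL95,Nak05}; see \cite[Sect.~3]{AI20}. If $Z$ is an irreducible component of $B_t(y)$ through $y$, then
\begin{equation}\label{diff}
\ord_Zs\geq\ord_ys-kt\qquad\text{for all }s\in H^0(Y,kM).
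\end{equation}

The construction of the fibration below goes back to Hwang and Keum \cite{HK03}; compare \cite[Lem.~3.2]{HLS26}. The point for us is the second estimate.

\begin{prop}\label{fibration}
Consider a sequence of pairs $(Y,M)$ as above, of fixed dimension $m$, whose widths $w$ satisfy $w^m/M^m\to\infty$. After passing to a subsequence, $Y$ has a rational fibration whose general fibre $F$ has a fixed codimension $p$, with $0<p<m$, such that the following hold.
\begin{enumerate}
\item We have $M^{m-p}\cdot F=O(M^m/w^p)$.
\item Let $f$ be a proper birational morphism from an open subset of $Y$ to a smooth variety $Y^\circ$. Let $M^\circ$ be a $\bQ$-divisor on $Y^\circ$ such that $M^\circ-f_*M$ is $\bQ$-effective, and let $\sN\subset\Omega_{Y^\circ}$ be the saturated conormal sheaf of the fibration. Let $C\subset Y^\circ$ be a smooth projective curve through a very general point, along which $\sN$ is a subbundle, with $\mu_{\max}(\Omega_{Y^\circ}|_C)\leq0$. Then
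\[
-\mathrm c_1(\sN)\cdot C\leq O(1)\cdot(M^\circ\cdot C)/w ,
\]
with a constant independent of $C$.
\end{enumerate}
\end{prop}

\begin{proof}
Pass to a subsequence along which all ratios $\eps_j(M)/w$ converge, and let $p$ be the number of nonzero limits. Then $p\geq1$, and $p<m$ by (\ref{mink}). Put $t=\eps_{p+1}(M)=o(w)$ and $u=\eps_p(M)/2$. The sets $B_t(y)\subset B_{2t}(y)\subset B_u(y)$ all have codimension $p$ at $y$.

\emph{Step 1: the fibration.} Let $F$ be a component of $B_t(y)$ through $y$ of codimension $p$. It is also a component of $B_{2t}(y)$ and of $B_u(y)$. A very general point $y'$ of $F$ is very general in $Y$. By (\ref{diff}), a section with $\ord_ys>2kt$ has $\ord_{y'}s>kt$. Hence $B_t(y')\subset B_{2t}(y)$, and the latter set equals $F$ near $y'$. Comparing dimensions, $B_t(y')=F$ near $y'$.

For very general $y$ the sets $B_t(y)$ are the fibres of a closed subset of $Y\times Y$. So for very general $y$ there is exactly one component $F(y)$ of $B_t(y)$ through $y$, and $F(y')=F(y)$ for very general $y'\in F(y)$. Thus $y\mapsto[F(y)]$ is a rational map to the Chow variety with general fibre $F(y)$. Blowing up $Y$, we may assume that it is a morphism. Then $F$ is smooth with trivial normal bundle.

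\emph{Step 2: the size of the fibres.} For suitable $k$, the set $B_u(y)$ is the base locus of the sections of $kM$ with $\ord_ys>ku$. By (\ref{diff}) these vanish to order at least $k(u-t)$ along $F$. Lemma~\ref{bezout} gives $(u-t)^pM^{m-p}\cdot F\leq M^m$, which is (1).

Restricting sections to $F$ shows that $\eps_j(M|_F)\geq\eps_{p+j}(M)$. By (\ref{mink}), applied on $F$ and on $Y$,
\[
w(M|_F)\prod_{j\geq2}\eps_{p+j}(M)\ \leq\ M^{m-p}\cdot F\ \leq\ \frac{m!\,w^p}{(u-t)^p}\prod_{j\geq1}\eps_{p+j}(M).
\]
Hence $w(M|_F)=O(t)=o(w)$.

\emph{Step 3: the conormal sheaf.} Put $\Phi=(\Omega_{Y^\circ}/\sN)|_C$. Let $\sN''$ be the last Harder--Narasimhan quotient of $\sN|_C$, let $-\mu\leq0$ be its slope, and let $\sN'$ be the kernel of $\sN|_C\to\sN''$. All subsheaves of $\Omega_{Y^\circ}|_C$ have nonpositive degree, so
\[
\mu_{\max}(\sN')\leq0,\qquad \mu_{\max}(\Phi)\leq-\mathrm c_1(\sN)\cdot C\leq p\mu .
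\]

Let $U=H^0(Y,kM)\subset H^0(Y^\circ,kM^\circ)$, with $k$ large and divisible. Near a point of $C$ choose coordinates $(z',z'')$ in which the leaves are given by $z'=\mathrm{const}$. Order the Taylor monomials lexicographically by their bidegree $(a,c)$ in $(z',z'')$. The leading term of a section is then a well-defined element of the fibre of $\Sym^a\sN\otimes\Sym^c\Phi\,(kM^\circ)$. Taking successive kernels gives a filtration of $U\otimes\sO_C$ whose graded pieces embed in these bundles. We refine it using $\sN'\subset\sN|_C$ and obtain graded pieces
\[
\sG_{abc}\subset\Sym^{a-b}\sN'\otimes\Sym^b\sN''\otimes\Sym^c\Phi\,(kM^\circ),
\]
of ranks $r_{abc}$. Their degrees add up to zero, so
\begin{equation}\label{wronsk}
0\leq\sum r_{abc}\,\bigl(kM^\circ\cdot C-b\mu+cp\mu\bigr).
\end{equation}

The ranks can be computed at a very general point $y\in C$. There $a$ is the order of vanishing along the fibre $F$ through $y$, so $a\leq kw$. The leading coefficient along $F$ lies in $H^0(F,kM)\otimes\Sym^a\sN_y$, and $c$ is its order at $y$. So $c\leq k\,w(M|_F)$, and
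\[
\sum_cr_{abc}\leq h^0(F,kM)\cdot\rank(\Sym^{a-b}\sN'\otimes\Sym^b\sN'').
\]
For $\vartheta>0$, the pieces with $b\leq\vartheta kw$ therefore have total rank at most
\[
h^0(F,kM)\,(\vartheta kw+1)(kw+1)^{p-1}.
\]
By (1), we can fix $\vartheta$, constant along the sequence, so that this is at most $\frac12\dim U$ for large $k$. Dividing (\ref{wronsk}) by $k\dim U$ gives
\[
\bigl(\tfrac12\vartheta w-p\,w(M|_F)\bigr)\mu\leq M^\circ\cdot C .
\]
Since $w(M|_F)=o(w)$, this proves (2).
\end{proof}

\subsection{Foliations on the projectivized tangent bundle}

\begin{setup}\label{fol}
Let $W$ be a polarized Calabi--Yau variety of dimension $d\geq2$. Let $\sF$ be a foliation of codimension $p$ on $\bP(\Omega_W)$, with saturated conormal sheaf $\sN$, and write $\det\sN=\sO(-a\xi-\pi^*B)$. Let $e$ be the rank of $\sF\cap\ker d\pi$ and $h$ the rank of $d\pi(\sF)$.

The pull-back of $\sF$ to the total space $TW_{\reg}$ is the kernel of a $p$-form $\sigma$ with values in $\sO(B)$, homogeneous of weight $a$ along the fibres. In local coordinates $(x,v)$, let $\sigma_0$ be the sum of the terms of $\sigma$ containing the largest number $q$ of differentials $dv$. A change of coordinates transforms $\sigma_0$ as a tensor, up to terms with fewer $dv$. So $\sigma_0$ is a nonzero map to a tensor sheaf,
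\begin{equation}\label{lead}
\sigma_0:\sO_W(-B)\longrightarrow\Sym^{a-q}\Omega_W\otimes\wedge^q\Omega_W\otimes\wedge^{p-q}\Omega_W .
\end{equation}
\end{setup}

\begin{prop}\label{vertical}
In Setup~\ref{fol}, assume that $\deg B=0$ and that $V_0=0$ in Theorem~\ref{hol}. Then $e\geq\min\{h,d-1\}$.
\end{prop}

\begin{proof}
We may replace $W$ by the cover $Y_1\times\dots\times Y_s$ of Theorem~\ref{hol}. The image of (\ref{lead}) has degree zero, so it is saturated and is a parallel line bundle. The group $G^\circ$ has no nontrivial characters. Hence we can trivialize $\sO_W(B)$ so that $\sigma_0$ is a parallel tensor.

Let $x$ be general and let $v\in V=T_xW$ be general. Let $A(v)\subset V$ be the vertical part of $\ker\sigma$ at $v$, and let $H(v)\subset V$ be the projection of $\ker\sigma$. Then $v\in A(v)$, $\dim A(v)=e+1$ and $\dim H(v)=h$. At $v$, the form $\sigma_0$ is decomposable with kernel $H(v)\oplus A(v)$.

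For $\kappa\in\Sym^2V^*\otimes V$, let $\beta(\kappa)$ be obtained from $\sigma_0$ by the derivation $dv\mapsto\kappa(dx,v)$, $dx\mapsto0$. This defines a parallel map $\beta$ between tensor bundles. Since $\sigma_0$ is decomposable,
\begin{equation}\label{kill}
\beta(\kappa)=0\quad\Longrightarrow\quad\kappa(H(v),v)\subset A(v).
\end{equation}

Let $\Gamma$ denote the Christoffel symbols of the Ricci-flat metric, so that $\bar\partial\Gamma=\Rm$ is its curvature. Write $\sigma$ in the smooth coframe $dx$, $\nabla v=dv+\Gamma(dx,v)$, and let $\sigma_1$ be the part with $q-1$ factors $\nabla v$. It is a global smooth tensor. Locally it is a holomorphic tensor minus $\beta(\Gamma)$. Hence
\begin{equation}\label{dbar}
\bar\partial\sigma_1=-\beta(\Rm).
\end{equation}

Let $\mathfrak g_j$ be the complexified Lie algebra of $G_j$, and put $K_j=(\Sym^2V_j^*\otimes V_j)\cap(V_j^*\otimes\mathfrak g_j)$. In the unitary case $K_j$ is the trace-free part of $\Sym^2V_j^*\otimes V_j$. In the symplectic case it is $\Sym^3V_j^*$. So the $K_j$ are pairwise non-isomorphic irreducible $G^\circ$-modules. The curvature lies in the holonomy algebra and has the K\"ahler symmetries. Thus $\Rm=\sum\Rm_j$, where $\Rm_j$ is a $(0,1)$-form with values in the bundle associated with $K_j$.

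We claim that $\beta(K_j)=0$ for all $j$. Otherwise Schur's lemma gives a parallel map $\psi$ such that $\psi\circ\beta$ is the projection of $\bigoplus K_l$ onto $K_j$. By (\ref{dbar}), $\Rm_j=-\bar\partial\psi(\sigma_1)$. So adding $\psi(\sigma_1)$ to the Chern connection and restricting to a slice gives a holomorphic connection on the tangent bundle of $(Y_j)_{\reg}$. By Hartogs' theorem it extends to the orbifold charts. Its second Chern form has type $(4,0)$, so $\hc_2(Y_j)$ vanishes on complete intersection surfaces. By (\ref{LT}), $Y_j$ is a torus quotient. This contradicts $G_j\neq1$ and proves the claim.

For nonzero $u,u'\in V_j$, the vectors $\kappa(u,u')$ with $\kappa\in K_j$ span $V_j$. To see this, take linear forms $\ell$ with $\ell(u)\ell(u')\neq0$. Use $\kappa=\ell^2\otimes z$ with $\ell(z)=0$ in the unitary case, and $\kappa=\ell^3$ in the symplectic case.

Let $J$ be the set of $j$ such that $H(v)$ projects nontrivially to $V_j$, and put $V_J=\bigoplus_{j\in J}V_j$. Then $H(v)\subset V_J$, and (\ref{kill}) gives $A(v)\supset V_J+\bC v$. If $V_J=V$, then $e=d-1$. Otherwise $v\notin V_J$, since $v$ is general, and $e\geq\dim V_J\geq h$.
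\end{proof}

\section{Calabi--Yau varieties with small second $\bQ$-Chern class}

We now prove Theorem~\ref{trichotomy} by contradiction, and deduce Theorem~\ref{main} from it.

\subsection{General setup}

\begin{setup}\label{setup}
Suppose that Theorem~\ref{trichotomy} fails for some $n$ and $\eta$. After rescaling, we get a sequence of $\bQ$-factorial Calabi--Yau varieties $X_i$ of dimension $n$ and ample $\bQ$-divisors $L_i$ with
\[
1\leq L_i^n\leq2,\qquad\hc_2(X_i)\cdot L_i^{n-2}\to0,
\]
none of which satisfies any of the three conclusions. We drop the index $i$, and all assertions are made for large $i$. Limits and the symbols $O$, $o$, $\asymp$ refer to $i\to\infty$.

For every birational contraction of $X$, including $X$ itself, the holonomy group acts irreducibly and $V_0=0$. This is because the first two conclusions fail.
\end{setup}

\begin{lem}\label{parallel}
In Setup~\ref{setup} the following hold along any subsequence.
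\begin{enumerate}
\item A pseudo-effective Weil divisor $B$ with $\deg B\to0$ becomes numerically trivial on a birational contraction $X_B$.
\item If a rank one subsheaf of a tensor sheaf has degree tending to $0$, then its general fibre is invariant under the holonomy group of some birational contraction of $X$.
\item A nonzero subsheaf of $\sT_X$ or $\Omega_X$ whose degree tends to $0$ has rank $n$.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma~\ref{small}(1), $B$ is not big. Since the third conclusion of Theorem~\ref{trichotomy} fails, $B$ has numerical dimension zero, and (1) follows from Lemma~\ref{small}(2). In (2), write the subsheaf as $\sO_X(-B)$. Then $B$ is pseudo-effective by Lemma~\ref{CP}. On $X_B$ the subsheaf has degree zero, so Theorem~\ref{hol}(1) applies. For (3), apply (2) to the determinant and use irreducibility.
\end{proof}

\subsection{Preparation for the proof of Theorem~\ref{trichotomy}}

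\begin{lem}\label{seshadri}
The Seshadri constant $\eps(L)$ at a very general point is bounded away from zero.
\end{lem}

\begin{proof}
By (\ref{mink}) it suffices to show that $w(L)$ is bounded. If it is not, apply Proposition~\ref{fibration} to a resolution of $X$, with $Y^\circ=X_{\reg}$, $M^\circ=L$ and $C$ a general curve. Along a subsequence we get $\sN\subset\Omega_X$ with $0<\rank\sN<n$ and $\deg\sN\to0$. This contradicts Lemma~\ref{parallel}(3).
\end{proof}

Theorem~\ref{sheaves} provides a single symmetric differential. The next step produces many. It uses derivatives as in Faltings' product theorem \cite{Fal91}.

\begin{prop}\label{positive}
After passing to a subsequence, $\rho(\Omega_X)\to0$.
\end{prop}

\begin{proof}
Consider all subsequences, all finite covers $g:X_1\to X$ of bounded degree, and all torsion-free quotients $\sQ$ of $g^*\Omega_X$ of constant rank $r\geq1$ with $\deg\sQ\to0$. The sheaf $\Omega_X$ itself is an example. Choose these data with $r$ minimal.

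By Theorem~\ref{sheaves} there are an effective $\bQ$-divisor $D$ on $X_1$ with $\deg D\to0$ and a nonzero section $s$ of $\Sym^k\sQ\,(kD)$. Replacing $s$ by a power, we may assume that $\ell=k/4r^2$ is an integer. The partial derivatives of order $j$ of $s$ along the fibres form a map
\[
\partial^js:\Sym^j\sQ^*(-kD)\longrightarrow\Sym^{k-j}\sQ .
\]
Let $Z_j$ be the base locus of its image in the generic fibre of $\bP(\sQ)$. This is the locus where $s$ has multiplicity greater than $j$.

\begin{subclaim}\label{empty}
The set $Z_{r\ell}$ is empty.
\end{subclaim}

\noindent\emph{Proof of Claim~\ref{empty}.}
Suppose that this fails along a subsequence. Choose nested irreducible components of $Z_{r\ell}\subset Z_{(r-1)\ell}\subset\dots\subset Z_0$. Their dimensions lie between $0$ and $r-2$, so two consecutive ones coincide. Thus some $Z_j$ has a component $\Lambda$ contained in $Z_{j+\ell}$. The derivatives of order $j$ vanish to order at least $\ell$ along $\Lambda$. Let $a\leq r-2$ be the dimension of $\Lambda$, let $b$ be its degree, and put $p=r-1-a$. Lemma~\ref{bezout} on a general fibre gives $b\leq(4r^2)^p$.

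Let $C\subset X_1$ be a general curve, and let $\Lambda_C$ be the restriction to $\bP(\sQ|_C)$ of the closure of $\Lambda$. Define the height $\operatorname{ht}(\Lambda)$ to be $\xi^{a+1}\cdot\Lambda_C$, normalized in the same way as $\deg$. The bundle $\sQ|_C$ is nef, being a quotient of a semistable bundle of degree zero. So $\xi$ is nef and heights are nonnegative. Moreover $\mu_{\min}(\sQ^*|_C)\geq-q$, where $q=\mathrm c_1(\sQ)\cdot C$.

Let $\mathfrak f$ be the class of a fibre of $\bP(\sQ|_C)$ and put $\zeta=\xi+(D\cdot C+q)\mathfrak f$. On the blow-up of the base ideal of $\partial^js$, the line bundle $\sO((k-j)\xi+k\pi^*D-E)$ is a quotient of the pull-back of $\Sym^j\sQ^*|_C$. Hence $k\zeta-E$ is nef. Lemma~\ref{bezout} gives
\[
\xi^{a+1}\cdot\Lambda_C\leq\zeta^{a+1}\cdot\Lambda_C\leq(4r^2)^p\zeta^r=(4r^2)^p\bigl((r+1)q+rD\cdot C\bigr).
\]
Therefore $\operatorname{ht}(\Lambda)\to0$.

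As $\deg g$ is bounded, the image $\bar\Lambda$ of $\Lambda$ in $\bP(\Omega_X)$ also has height tending to $0$. Let $\bar b$ be its degree. Its Chow form spans a saturated rank one subsheaf of $(\Sym^{\bar b}\sT_X)^{\otimes(a+1)}$ of degree $-\operatorname{ht}(\bar\Lambda)$; see \cite[Sect.~1]{Zha96}. By Lemma~\ref{parallel}(2), the general fibre of $\bar\Lambda$ is invariant under the holonomy group $G$ of a birational contraction of $X$. Its irreducible components are then invariant under the complexification of $G^\circ$. Since $V_0=0$, this group has finitely many orbits on $T_xX$, and their closures are sums of some of the $V_j$. So every geometric component of $\Lambda$ is a linear space.

One of these components is defined over a cover of $X_1$ of degree at most $b$. There it equals $\bP(\sQ')$ for a quotient $\sQ'$ of the pull-back of $\sQ$. We have $\rank\sQ'=a+1<r$ and $0\leq\deg\sQ'\leq\operatorname{ht}(\Lambda)\to0$. This contradicts the minimality of $r$ and proves Claim~\ref{empty}.

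\smallskip
By the claim and Lemma~\ref{rho}(1),(2),
\[
(k-r\ell)\rho(\sQ)\leq r\ell\,\rho(\sQ^*)+k\deg D\leq r\ell\bigl((2r-1)\rho(\sQ)+\deg\sQ\bigr)+k\deg D .
\]
As $2r^2\ell=k/2$, we get $\rho(\sQ)\leq\deg\sQ+2\deg D\to0$. Hence $\rho(\sQ^*)\to0$ as well.

On the Galois closure of $g$, the boundedly many conjugates of $\sQ^*\subset g^*\sT_X$ generically span the pull-back of a nonzero saturated subsheaf $\sG\subset\sT_X$. So $\rho(\sG)\to0$, and thus $\deg\sG\to0$. By Lemma~\ref{parallel}(3), $\sG=\sT_X$. Lemma~\ref{rho}(1) now gives $\rho(\Omega_X)\to0$.
\end{proof}

We pass to this subsequence. By Lemma~\ref{rho}(3) there is an effective $\bQ$-divisor $D$ on $X$, with $\deg D\to0$, such that a multiple of $\xi+\pi^*D$ has no base point on the general fibre of $\bP(\Omega_X)$. Choose integers $R$ with
\[
R\to\infty,\qquad R\deg D\leq1 .
\]

Let $W$ be $X$ or $X\times X$, and put $d=\dim W$. For a divisor $P$ on $X$, let $P_W$ be $P$ in the first case and $\mathrm{pr}_1^*P+\mathrm{pr}_2^*P$ in the second. In both cases a multiple of $\xi+\pi^*D_W$ has no base point on the general fibre of $Y^\circ=\bP(\Omega_W)$. For $c\in\{1,2\}$ put
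\[
M^\circ=R\,\xi+\pi^*(L+cRD)_W,\qquad\theta_d=\frac{d-1}{2d-1}.
\]

\begin{prop}\label{minima}
There are constants $c_1,c_2>0$ such that the following hold at a very general point $y\in Y^\circ$.
\begin{enumerate}
\item Every nonzero section of $kM^\circ$ has order at most $c_2kR^{\theta_d}$ at $y$.
\item For large and divisible $k$, the sections of $kM^\circ$ separate jets of order $\lceil c_1kR^{\theta_d}\rceil$ at $y$.
\end{enumerate}
\end{prop}

\begin{proof}
For each member of the sequence choose a sufficiently divisible integer $k_0$, in an arbitrary way. Let $M$ be $1/k_0$ times the moving part of $|k_0M^\circ|$, on a smooth projective model $Y$ of $Y^\circ$ on which this moving part is free. Put $m=2d-1$. We show that $M$ is big and that all $\eps_j(M)$ are $\asymp R^{\theta_d}$. Since the choice of $k_0$ is arbitrary, this gives (1). It gives (2) by the description of Seshadri constants in terms of jets \cite[Thm.~5.1.17]{Laz04}.

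\emph{Step 1: degrees.} Let $\xi'$ be $1/(k_0R)$ times the moving part of $|k_0R(\xi+\pi^*D_W)|$, which we may also assume to be free on $Y$. It agrees with $\xi$ on a general fibre of $\pi$, and $M-\pi^*L_W-R\xi'$ is $\bQ$-effective. Let $F$ be a subvariety through a very general point, with $\dim\pi(F)=h$ and $\dim F=e+h$. Then
\begin{equation}\label{lower}
M^{e+h}\cdot F\ \geq\ R^e\,\xi'^{\,e}\cdot(\pi^*L_W)^h\cdot F\ \geq\ R^e\,L_W^h\cdot\pi(F)\ \geq\ R^e\,\eps(L)^h .
\end{equation}
We used here that $\eps(L_W)\geq\eps(L)$. Taking $F=Y$ and using Lemma~\ref{seshadri} bounds $M^m$ from below. Lemma~\ref{h0}, applied to $\Sym^{kR}\Omega_W$, bounds it from above. The result is
\begin{equation}\label{vol}
M^m\asymp R^{d-1}=R^{m\theta_d}.
\end{equation}
By (\ref{mink}) it remains to show that $w(M)^m=O(M^m)$. Suppose that this fails, and pass to a subsequence to which Proposition~\ref{fibration} applies. We obtain a fibration with general fibre $F$. Let $\sN,a,B,e,h$ be attached to it as in Setup~\ref{fol}.

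\emph{Step 2: the degree of $B$ tends to zero.} Let $C_0\subset W$ be a general curve. On $\bP(\Omega_W|_{C_0})$ the class $\xi$ is nef and $\xi^d=0$. Let $\mathfrak f$ be the class of a fibre, and let $C$ be a very general complete intersection curve of multiples of $\xi+\epsilon\mathfrak f$, where $\epsilon>0$ is rational. Then $\xi\cdot C=(d-1)\epsilon\,\mathfrak f\cdot C$. The curve $C$ misses the locus of codimension two where $\sN$ is not a subbundle.

The sheaf $\Omega_{Y^\circ}$ is an extension of a subsheaf of $\pi^*\Omega_W(-\xi)$ by $\pi^*\Omega_W$. So $\mu_{\max}(\Omega_{Y^\circ}|_C)\leq0$. Apply Proposition~\ref{fibration}(2) and let $\epsilon\to0$. Computing degrees with $L_W$, we find
\[
\deg B\leq O(1)\cdot\deg(L+cRD)_W\big/w(M)\longrightarrow0 .
\]
Also $\deg B\geq0$ by (\ref{lead}) and Lemma~\ref{CP}.

\emph{Step 3: contracting $B$.} If $W=X$, then $B$ is pseudo-effective by (\ref{lead}) and Lemma~\ref{CP}, and we put $W'=X_B$.

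Let $W=X\times X$. Since $V_0=0$, there is no nonzero holomorphic $1$-form on $X_{\reg}$. So a resolution of $X$ has irregularity zero, and $B\sim\mathrm{pr}_1^*B_1+\mathrm{pr}_2^*B_2$. Restricting (\ref{lead}) to general slices shows that $B_1$ and $B_2$ are pseudo-effective. Their degrees tend to $0$ by Step 2. Both become numerically trivial on $X'=X_{B_1+B_2}$, and we put $W'=X'\times X'$.

In either case $W'$ has $V_0=0$ and, outside codimension two, is an open subset of $W$. So our foliation satisfies the hypotheses of Proposition~\ref{vertical} on $W'$. Hence $e\geq\min\{h,d-1\}$. As $h\leq d$, this gives $de\geq(d-1)h$, that is, $e\geq\theta_d(e+h)$.

On the other hand, Proposition~\ref{fibration}(1) and (\ref{vol}) give
\[
M^{e+h}\cdot F=O\bigl(M^m/w(M)^{m-e-h}\bigr)=o\bigl(R^{\theta_d(e+h)}\bigr)=o(R^e).
\]
This contradicts (\ref{lower}) and Lemma~\ref{seshadri}.
\end{proof}

\subsection{Proof of Theorem~\ref{trichotomy}}
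We show that Proposition~\ref{minima}(2) for $X\times X$ is incompatible with Proposition~\ref{minima}(1) for $X$. The reason is that $\theta_{2n}>\theta_n$.

Let $W=X\times X$ and $Z=\bP(\Omega_W)$, so that $\dim Z=4n-1$. Put $P=L+RD$ and $M_Z=R\xi+\pi^*P_W$. By Proposition~\ref{minima}(2) there are rational numbers $\lambda\asymp R^{\theta_{2n}}$ such that, for large and divisible $k$, the sections of $kM_Z$ separate jets of order $j=\lambda k$ at a very general point. The bundle of $j$-jets has rank
\[
N=\binom{j+4n-1}{4n-1}.
\]
Choose an $N$-dimensional space $U\subset H^0(Z,kM_Z)$ whose $j$-jets are generically independent. Let $\Psi\neq0$ be their determinant. The determinant of the jet bundle has class $N\bigl(kM_Z+\frac{j}{4n}K_Z\bigr)$, and $K_Z\sim_\bQ-2n\xi$. So the class of $\Psi$ is $\bQ$-linearly equivalent to
\[
Nk\bigl((R-\tfrac{\lambda}{2})\xi+\pi^*P_W\bigr).
\]

\emph{Step 1: $\Psi$ vanishes to high order over the diagonal.} A point of $Z$ is a pair $(v,v')$ of tangent vectors to $X_{\reg}$, not both zero, up to a common scalar. For $t\in\bC^*$, let $S_t\subset Z$ be the submanifold of points $[v,tv]$. It is isomorphic to $\bP(\Omega_X)$. Its conormal bundle is an extension of $\pi^*\Omega_X(-\xi)$ by $\pi^*\Omega_X$. Hence vanishing to order $2j$ along $S_t$ imposes on $H^0(Z,kM_Z)$ at most
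\[
\sum_{a+b<2j}h^0\bigl(X,\ \Sym^a\Omega_X\otimes\Sym^b\Omega_X\otimes\Sym^{kR-b}\Omega_X\,(2kP)\bigr)
\]
linear conditions. We have $\deg P\leq3$. By Lemma~\ref{h0}, for large $k$ this sum is at most a dimensional constant times $\lambda^{2n}R^{n-1}k^{4n-1}$. Its ratio to $N$ is
\[
O\bigl(R^{n-1}/\lambda^{2n-1}\bigr)=O\bigl(R^{(2n-1)(\theta_n-\theta_{2n})}\bigr)\longrightarrow0 .
\]
So, for each $t$, the space $U$ has a basis of which at least $N/2$ members vanish to order $2j$ along $S_t$. The $j$-jets of these members vanish to order $j$ along $S_t$. Thus
\[
\ord_{S_t}\Psi\geq Nj/2=Nk\lambda/2\qquad\text{for every }t\in\bC^* .
\]

\emph{Step 2: restriction to a slice.} A suitable power of $\Psi$ is a section of $l\bigl((R-\frac\lambda2)\xi+\pi^*P_W\bigr)$, for some integer $l>0$, that vanishes to order at least $l\lambda/2$ along every $S_t$. View it as a function of $(v,v')\in TX_{\reg}\times TX_{\reg}$ with values in $\sO(lP_W)$, polynomial along the fibres. It has order at least $l\lambda/2$ at all points $(v,tv)$.

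The set of these points is stable under rescaling $v'$. So each bihomogeneous component of the function has the same property. Choose a nonzero component, and let $a\leq lR$ be its degree in $v$. Set $v'=v_0$ for a very general $v_0$. We obtain a nonzero section of $a\xi+l\pi^*P$ on $\bP(\Omega_X)$, of order at least $l\lambda/2$ at the very general point $[v_0]$.

The class $(lR-a)(\xi+\pi^*D)+a\pi^*D$ is $\bQ$-effective. Adding it to $a\xi+l\pi^*P$ gives $l\bigl(R\xi+\pi^*(L+2RD)\bigr)$. Proposition~\ref{minima}(1), with $W=X$ and $c=2$, now yields
\[
\lambda/2\leq c_2R^{\theta_n}.
\]
This is impossible, since $\lambda\asymp R^{\theta_{2n}}$, $\theta_{2n}>\theta_n$ and $R\to\infty$. So Setup~\ref{setup} cannot occur. \qed

\subsection{Proof of Theorem~\ref{main} and Corollary~\ref{rankone}}
Let $\delta_n$ be given by Theorem~\ref{trichotomy} with $\eta=1$. Suppose that (\ref{gap}) fails for some $L$, which by continuity we may take to be rational. The third conclusion of Theorem~\ref{trichotomy} is excluded because $X$ is unfibred. It remains to rule out a birational contraction $X\dashrightarrow X'$ such that $\sT_{X'}$ is decomposable and $X'$ is not a torus quotient.

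For such an $X'$, let $V'$ be the sum of the $G$-translates of $V_1$ in Theorem~\ref{hol}. It is an irreducible $G$-module, so $V'\neq T_xX'$. Project the product cover onto the factors belonging to $V'$. The fibres of this projection are tangent to the pull-back of a subsheaf of $\sT_{X'}$. So, on the Galois closure of the cover, the Stein factorization of the projection is Galois-equivariant. It descends to a surjective morphism $X'\to S$ with $0<\dim S<n$.

Pull back a general very ample divisor from $S$ and take its strict transform on $X$. This divisor moves in a pencil, so its numerical dimension is positive. It is not big, because its image on $X'$ is not big. This contradicts the assumption that $X$ is unfibred, and Theorem~\ref{main} follows.

If $X$ is $\bQ$-factorial of Picard number one, then it is unfibred and every birational contraction of $X$ is an isomorphism. So the inequality in Corollary~\ref{rankone} is (\ref{gap}). By \cite[Cor.~1.6]{Bir23}, Calabi--Yau varieties of dimension $n$ carrying an ample Weil divisor of bounded volume form a bounded family. Finally, a simply connected manifold is not a torus quotient, by purity of the branch locus. \qed

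\begin{thebibliography}{OAI26b}

\bibitem[AI20]{AI20} F. Ambro, A. Ito, \emph{Successive minima of line bundles}, Adv. Math. 365 (2020).

\bibitem[Bir23]{Bir23} C. Birkar, \emph{Geometry of polarised varieties}, Publ. Math. IH\'ES 137 (2023), 47--105.

\bibitem[CP19]{CP19} F. Campana, M. P\u aun, \emph{Foliations with positive slopes and birational stability of orbifold cotangent bundles}, Publ. Math. IH\'ES 129 (2019), 1--49.

\bibitem[CT06]{CT06} J. Cheeger, G. Tian, \emph{Curvature and injectivity radius estimates for Einstein 4-manifolds}, J. Amer. Math. Soc. 19 (2006), 487--525.

\bibitem[CGG24]{CGG24} B. Claudon, P. Graf, H. Guenancia, \emph{Equality in the Miyaoka--Yau inequality and uniformization of non-positively curved klt pairs}, C. R. Math. 362 (2024).

\bibitem[Dru18]{Dru18} S. Druel, \emph{A decomposition theorem for singular spaces with trivial canonical class of dimension at most five}, Invent. Math. 211 (2018), 245--296.

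\bibitem[EKL95]{EKL95} L. Ein, O. K\"uchle, R. Lazarsfeld, \emph{Local positivity of ample line bundles}, J. Differential Geom. 42 (1995), 193--219.

\bibitem[Fal91]{Fal91} G. Faltings, \emph{Diophantine approximation on abelian varieties}, Ann. of Math. 133 (1991), 549--576.

\bibitem[FM24]{FM24} H. Fang, B. Ma, \emph{On a fully nonlinear elliptic equation with differential forms}, Adv. Math. 454 (2024). Numbering as in arXiv:2309.15451.

\bibitem[Fle84]{Fle84} H. Flenner, \emph{Restrictions of semistable bundles on projective varieties}, Comment. Math. Helv. 59 (1984), 635--650.

\bibitem[Gon11]{Gon11} Y. Gongyo, \emph{On the minimal model theory for dlt pairs of numerical log Kodaira dimension zero}, Math. Res. Lett. 18 (2011), 991--1000.

\bibitem[GGK19]{GGK19} D. Greb, H. Guenancia, S. Kebekus, \emph{Klt varieties with trivial canonical class: holonomy, differential forms, and fundamental groups}, Geom. Topol. 23 (2019), 2051--2124.

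\bibitem[GKP16]{GKP16} D. Greb, S. Kebekus, T. Peternell, \emph{\'Etale fundamental groups of Kawamata log terminal spaces, flat sheaves, and quotients of abelian varieties}, Duke Math. J. 165 (2016), 1965--2004.

\bibitem[Gro78]{Gro78} M. Gromov, \emph{Almost flat manifolds}, J. Differential Geom. 13 (1978), 231--241.

\bibitem[HMX14]{HMX14} C. Hacon, J. McKernan, C. Xu, \emph{ACC for log canonical thresholds}, Ann. of Math. 180 (2014), 523--571.

\bibitem[HS01]{HS01} N. Hitchin, J. Sawon, \emph{Curvature and characteristic numbers of hyper-K\"ahler manifolds}, Duke Math. J. 106 (2001), 599--615.

\bibitem[HP19]{HP19} A. H\"oring, T. Peternell, \emph{Algebraic integrability of foliations with numerically trivial canonical bundle}, Invent. Math. 216 (2019), 395--419.

\bibitem[HLS26]{HLS26} Z. Hu, K. Liu, Y. Shen, \emph{Uniform indices and effective Iitaka fibrations}, preprint arXiv:2612.25064.

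\bibitem[HL10]{HL10} D. Huybrechts, M. Lehn, \emph{The geometry of moduli spaces of sheaves}, second edition, Cambridge University Press, 2010.

\bibitem[HK03]{HK03} J.-M. Hwang, J. Keum, \emph{Seshadri-exceptional foliations}, Math. Ann. 325 (2003), 287--297.

\bibitem[Jac16]{Jac16} A. Jacob, \emph{The Yang--Mills flow and the Atiyah--Bott formula on compact K\"ahler manifolds}, Amer. J. Math. 138 (2016), 329--365.

\bibitem[Kan26]{Kan26} A. Kanazawa, \emph{Chern bounds and tangent geometry of polarized Calabi--Yau threefolds}, preprint arXiv:2609.17513.

\bibitem[KW14]{KW14} A. Kanazawa, P. M. H. Wilson, \emph{Trilinear forms and Chern classes of Calabi--Yau threefolds}, Osaka J. Math. 51 (2014), 203--213.

\bibitem[LA26]{LA26} \emph{Log abundance via pluricanonical nonvanishing}, preprint arXiv:2612.25116.

\bibitem[Laz04]{Laz04} R. Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

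\bibitem[LT18]{LT18} S. Lu, B. Taji, \emph{A characterization of finite quotients of Abelian varieties}, Int. Math. Res. Not. (2018), 292--319.

\bibitem[Nak05]{Nak05} M. Nakamaye, \emph{Seshadri constants at very general points}, Trans. Amer. Math. Soc. 357 (2005), 3285--3297.

\bibitem[Nak04]{Nak04} N. Nakayama, \emph{Zariski-decomposition and abundance}, MSJ Memoirs 14, 2004.

\bibitem[OAI26a]{OAI26a} OpenAI, \emph{Log abundance in characteristic zero}, preprint, September 2026.

\bibitem[OAI26b]{OAI26b} OpenAI, \emph{Uniform pluricanonical Iitaka fibrations}, preprint, October 2026.

\bibitem[Pop16]{Pop16} D. Popovici, \emph{Sufficient bigness criterion for differences of two nef classes}, Math. Ann. 364 (2016), 649--655.

\bibitem[SBW94]{SBW94} N. I. Shepherd-Barron, P. M. H. Wilson, \emph{Singular threefolds with numerically trivial first and second Chern classes}, J. Algebraic Geom. 3 (1994), 265--281.

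\bibitem[Sib15]{Sib15} B. Sibley, \emph{Asymptotics of the Yang--Mills flow for holomorphic vector bundles over K\"ahler manifolds: the canonical structure of the limit}, J. Reine Angew. Math. 706 (2015), 123--191.

\bibitem[Tom10]{Tom10} M. Toma, \emph{A note on the cone of mobile curves}, C. R. Math. 348 (2010), 71--73.

\bibitem[Vie95]{Vie95} E. Viehweg, \emph{Quasi-projective moduli for polarized manifolds}, Springer, 1995.

\bibitem[Yau78]{Yau78} S.-T. Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation I}, Comm. Pure Appl. Math. 31 (1978), 339--411.

\bibitem[Zha96]{Zha96} S. Zhang, \emph{Heights and reductions of semi-stable varieties}, Compositio Math. 104 (1996), 77--105.

\end{thebibliography}
\end{document}
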